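# The Clifford torus minimizes area in its Hamiltonian isotopy class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Oh's conjecture for the Clifford torus in $\mathbb C^2$. Every image of $S^1(r)\times S^1(r)$ under a Hamiltonian diffeomorphism has area at least $4\pi^2r^2$, and only congruent copies attain this value. The proof filters a sheaf attached to the torus by Lagrangian phase and estimates each step of the filtration through an obstacle problem for the Laplacian.

## 1. Introduction

Let $\mathbb T_r=\{|z_1|=|z_2|=r\}\subset\mathbb C^2$ and $A=\pi r^2$. In 1993 Oh [Oh2] proved that $\mathbb T_r$ is stable for area under Hamiltonian deformations, and conjectured that it minimizes area in its whole Hamiltonian isotopy class. We prove this.

**Theorem.** *Let $L$ be the image of $\mathbb T_r$ under a Hamiltonian diffeomorphism of $\mathbb C^2$. Then*
$$\operatorname{Area}(L)\ \ge\ 4\pi A=\operatorname{Area}(\mathbb T_r).$$
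*Equality holds if and only if $L$ is obtained from $\mathbb T_r$ by a unitary map and a translation.*

**Previous results.** Viterbo [Vi] proved a lower bound with a non-sharp constant. The sharp bound was known for Hamiltonian stationary tori (Anciaux [An]) and for deformations inside the round three-sphere (see Evans–Lotay–Schulze [ELS]). The latter paper also shows that the Clifford torus does not minimize entropy under Hamiltonian deformations, even locally, and that it is unstable under Lagrangian mean curvature flow.

Lee and Yeon [LY] recently proved the Lagrangian Willmore conjecture. By work of Minicozzi [Mi], this would imply Oh's conjecture if a smooth area minimizer existed, a problem they record as open.

The sharp results for $\mathbb{RP}^n\subset\mathbb{CP}^n$ (Kleiner–Oh [Oh1]) and $S^1\times S^1\subset S^2\times S^2$ [IOS] combine integral geometry with non-displaceability, which fails in $\mathbb C^2$. In $\mathbb C^n$ with $n\ge3$, most product tori are not minimizers [IO]. We do not treat unequal radii, higher dimensions or $\mathbb{CP}^n$.

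**Outline.** The torus $L$ lifts to a Legendrian cylinder $\Lambda\subset\mathbb C^2\times\mathbb R_t$ that is $A$-periodic in $t$. This cylinder is the microsupport of a complex of sheaves $F$ (§2). We cut $F$ off below some height and move the cut down through one period. Each move has a cost: the translation in $t$ needed to annihilate the piece added.

A trace argument shows that the total cost is at least $A$ (§3). We construct canonical cuts using superharmonicity, and show that this notion is invariant under the Legendre transform (§4). A period can then be split into small steps, each governed by a linear equation in suitable coordinates. A step that sweeps out area $a$ on $\Lambda$ costs at most $(1+o(1))a/4\pi$ (§5). The steps together sweep out $L$ exactly once (§6).

The sheaf framework is due to Kashiwara–Schapira [KS] and Tamarkin [Tam]. Periodic sheaves appear in Chiu's non-squeezing theorem [Ch]. Filtering by phase is suggested by the Thomas–Yau–Joyce programme [Jo], and our truncations are tilts in the sense of [HRS].

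We use three facts of planar potential theory.

**(P1)** [APR, Theorem 1.1] If $u\in L^1_{\rm loc}$ and $\Delta u$ is a measure, then its absolutely continuous part vanishes a.e. on $\{u=0\}$.

**(P2)** [Ca] Let $w\ge0$ be continuous and let $\phi>0$ be smooth. If $\Delta w\le\phi$, with equality on $\{w>0\}$, then the free boundary $\partial\{w>0\}$ has measure zero.

**(P3)** [Tal] If $\Omega$ is bounded and smooth, $\Delta g=-1$ in $\Omega$ and $g=0$ on $\partial\Omega$, then $0\le g\le|\Omega|/4\pi$.

## 2. The sheaf of a torus

### 2.1. Causal sheaves

Sheaves are over $k=\mathbb F_2$, on $X=\mathbb R^2_q\times\mathbb R_t$. To a covector $\xi\cdot dq-\zeta\,dt$ with $\zeta>0$ we associate the point $(q,p,t)$ with $p=\xi/\zeta$. We write $\operatorname{ss}(G)$ for the set of points obtained in this way from the microsupport $SS(G)$. For smooth $f$, both $k_{\{t>f\}}$ and $k_{\{t\le f\}}$ have $\operatorname{ss}=\{(q,\nabla f,f)\}$. We identify $(q,p)$ with $q+ip\in\mathbb C^2$. The *front* of a Legendrian is its projection to $X$.

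A sheaf $M$ is *$R$-causal* if $SS(M)\subset\{|\xi|\le R\zeta\}$, and *causal* if this holds for some $R$. Put $\gamma=\{t\ge R|q|\}$. The $R$-causal sheaves are the pull-backs of sheaves for the $\gamma$-topology ([KS, §3.5 and Proposition 5.2.3], [KS2]). This has the following consequences.

- They are closed under kernels, cokernels and extensions. A complex satisfies the microsupport bound if and only if its cohomology sheaves do.
- A germ at $x$ extends uniquely along $x+\gamma$. This gives *propagation maps* $M_x\to M_y$ for $y\in x+\gamma$. A subsheaf preserved by these maps is $R$-causal.
- On half-open vertical intervals,
$$R\Gamma_c(\{q\}\times(a,b];M)=0.\tag{2.1}$$

Let $\mathcal C$ be the full subcategory of the derived category consisting of locally bounded complexes whose cohomology sheaves, for some common $R$, are $R$-causal with compact support in $\{|q|\le R\}$. For objects of $\mathcal C$, (2.1) also holds on $(-\infty,b]$, $(a,\infty)$ and $\mathbb R$.

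Let $T_c$ be push-forward by $t\mapsto t+c$. For $c\ge0$ there is Tamarkin's natural morphism $\tau_c:T_cG\to G$, with $\tau_{c+c'}=\tau_c\circ T_c\tau_{c'}$ [Tam, GS]. On stalks it is propagation from $(q,t-c)$ to $(q,t)$. It is defined by convolution in $t$, so it commutes with integral transforms that are invariant under translation in $t$.

### 2.2. Shears and the Legendre transform

For smooth $P(q)$, let $S_P$ be push-forward by $(q,t)\mapsto(q,t+P(q))$. It is an auto-equivalence of $\mathcal C$, and acts on $\operatorname{ss}$ by $(q,p,t)\mapsto(q,p+\nabla P,t+P)$.

Let $\pi,\pi'$ be the two projections of $\{t=t'+q\cdot q'\}\subset X\times X$, and set
$$\mathfrak FG=R\pi'_!\,\pi^{-1}G\,[1],\qquad \chi(q,p,t)=(p,-q,t-p\cdot q).$$

**Lemma 2.1.** *$\mathfrak F$ is an auto-equivalence of $\mathcal C$, its square is pull-back by $q\mapsto-q$, and $\operatorname{ss}(\mathfrak FG)=\chi(\operatorname{ss}G)$.*

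*Proof.* The map $\pi$ is a submersion, and $\pi'$ is proper on the support of $\pi^{-1}G$. By [KS, Propositions 5.4.4 and 5.4.5], every nonzero covector in $SS(\mathfrak FG)$ has $\zeta>0$, and
$$\operatorname{ss}(\mathfrak FG)\subset\chi(\operatorname{ss}G)\subset\{|q|,|p|\le R\}.$$
The cohomology sheaves of $\mathfrak FG$ are thus locally constant on $\{|q|>R\}$. Each has bounded support on vertical lines, so they vanish there. It follows that $\mathfrak FG\in\mathcal C$.

The stalks of the kernel of $\mathfrak F^2[-2]$ are the complexes $R\Gamma_c(\{q':t-t''=q'\cdot(q+q'')\};k)$. So this kernel is an extension of $k_{\{q''=-q,\,t''=t\}}[-2]$ by $k_{\{q''\ne-q\}}[-1]$. The latter acts as zero by (2.1). This identifies $\mathfrak F^2$. Equality of microsupports follows from $\mathfrak F^4\cong\mathrm{id}$ and $\chi^4=\mathrm{id}$. ∎

Call a finite composition of $\mathfrak F^{\pm1}$ and polynomial shears an *elementary* functor. Elementary functors commute with $T_c$ and $\tau_c$. They preserve $\mathbb R$-constructibility, boundedness above in degree, vanishing for $t\gg0$, and vanishing for $t\ll0$. They also preserve simplicity along a smooth Legendrian [KS, §7.5].

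### 2.3. The standard torus

Put $\rho=\sqrt2\,r$. The torus $\mathbb T_r$ is unitarily equivalent to
$$L_0=\{\rho e^{i\varphi}e:\ \varphi\in\mathbb R,\ e\in S^1\subset\mathbb R^2\}.$$
Integrating $dt=p\cdot dq$ gives a Legendrian cylinder $\Lambda_0$ covering $L_0$, with deck group generated by $t\mapsto t+A$. Its front is the chain of spindles
$$t=mA\pm w(|q|),\quad m\in\mathbb Z,\qquad w(x)=\int_x^\rho\sqrt{\rho^2-y^2}\,dy.$$
Consecutive spindles touch at their tips, since $w(0)=A/2$.

Let $\Sigma=\{|q|<\rho,\ -w(|q|)<t\le w(|q|)\}$. On the slab $|t|<A/2$, the sheaf $k_\Sigma$ is simple with microsupport $\Lambda_0$.

On the slab $0<t<A$, use the coordinate $t'$ defined by $t=A/2+\int_0^{t'}\sqrt{\rho^2-y^2}\,dy$. The front becomes the cone $|t'|=|q|$. Let $\operatorname{pr}$ forget $e\in S^1$, and put
$$K=\operatorname{Cone}\big(k\to R\operatorname{pr}_*k_{\{(q,t',e)\,:\,t'\le q\cdot e\}}\big)[1].$$
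This is the wave-front sheaf of [GKS]. Its nonzero cohomology sheaves are $H^0K=k_{\{t'\le-|q|\}}$ and $H^{-2}K=k_{\{t'>|q|\}}$. The direct image estimate places its nonzero microsupport on $\Lambda_0$.

Thus $K\cong k_\Sigma$ for $0<t<A/2$, and $K\cong T_Ak_\Sigma[2]$ for $A/2<t<A$. Glue the complexes $T_{mA}k_\Sigma[2m]$ and $T_{mA}K[2m]$. There are no triple overlaps, so a Mayer–Vietoris triangle suffices. We obtain a constructible $F_0\in\mathcal C$, simple along $\operatorname{ss}(F_0)=\Lambda_0$, with $T_{-A}F_0[-2]\cong F_0$.

### 2.4. General tori

Call $F$ *admissible* if $F=\Phi F_0$ with $\Phi$ elementary. Then $F$ is constructible and simple along $\Lambda=\operatorname{ss}(F)$, and it inherits an isomorphism
$$u:T_{-A}F[-2]\xrightarrow{\ \sim\ }F.\tag{2.2}$$
The cylinder $\Lambda$ covers a real-analytic torus $L(F)\subset\mathbb C^2$. We give $\Lambda$ the area measure pulled back from $L(F)$.

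Call an admissible $F$ *generic* if, outside finitely many *exceptional* vertical lines, its front is locally a single smooth sheet, a transverse crossing of two smooth sheets, or a cusp edge.

**Lemma 2.2.** *Let $\Phi_1,\dots,\Phi_N$ be elementary. Every Hamiltonian image $L$ of $\mathbb T_r$ is a $C^\infty$ limit of tori $L(F)$ for which all $\Phi_jF$ are generic.*

*Proof.* The symplectic maps induced by elementary functors form a group containing $Sp(4,\mathbb R)$ and the flows of the Hamiltonians $q_1^m$. It therefore contains the flows of all powers of linear forms. These powers span the polynomials. Polynomial approximation and splitting of flows show that the group approximates every Hamiltonian diffeomorphism in $C^\infty$ on compact sets (compare [Tu]).

The conditions on the fronts hold for an open dense set of Legendrian tori in $\mathbb C^2\times\mathbb R/A\mathbb Z$ [Ar]. Small Legendrian perturbations correspond to small Hamiltonian perturbations of the embedded torus $L$. Combining the two approximations proves the lemma. ∎

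## 3. The cost of one period

**Proposition 3.1.** *Let $F$ be admissible and let $\iota:G\to F$ be a morphism in $\mathcal C$. Suppose that $G$ is constructible, that $G=0$ for $t\ll0$, and that $\iota$ is an isomorphism for $t\gg0$. Put*
$$G^+=T_{-A}G[-2],\qquad \iota^+=u\circ T_{-A}\iota[-2]:G^+\to F.$$
*If $c>0$ and $\tau_c\circ T_c\iota^+:T_cG^+\to F$ factors through $\iota$, then $c\ge A$.*

*Proof.* Applying an elementary functor, we may assume $F=F_0$. Suppose $\varepsilon=A-c>0$ and put $G'=T_{-\varepsilon}G$. The factorization is a class
$$\psi\in\operatorname{Hom}(G',G[2])=H^2(X;R\mathcal Hom(G',G)).$$

The set $\operatorname{ss}(G)$ is subanalytic and isotropic. On each stratum of $\{(x,s):x,\ x+s\partial_t\in\operatorname{ss}(G)\}$ we have $dt=p\cdot dq=d(t+s)$. Hence $s$ takes only countably many values on this set. Increasing $c$ preserves the hypothesis, so we may assume that $SS(G')\cap SS(G)$ lies in the zero section.

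Write $D'=R\mathcal Hom(\,\cdot\,,k_X)$. By [KS, Proposition 5.4.14] we can form the trace morphism
$$R\mathcal Hom(G',G)\cong D'G'\otimes G\xrightarrow{1\otimes\tau_\varepsilon}D'G'\otimes G'\longrightarrow k_X .$$
Its source is supported in $\{|q|\le R\}$. So $\psi$ has a trace in $H^2_{\{|q|\le R\}}(X;k)=k$, which can be computed in $H^2_c(\mathbb R^2;k)$ on any horizontal plane. On a plane with $t\ll0$ it is zero.

Now take the plane $t=mA+c/2$ with $m\gg0$, and suppress the common shift $[2m]$. Let $B$ be the open disc $\{w(|q|)>c/2\}$. On this plane $G=k_{\bar B}$ and $G'=k_B[2]$, and $\psi$ is the natural map $k_B\to k_{\bar B}$. The plane is transverse to the front, so $D'G'$ restricts to $k_{\bar B}[-2]$. Thus $\psi$ restricts to the generator of $H^2(D'G'\otimes G)=H^0(\bar B;k)$.

The cylinder $\Lambda_0$ has no point with $p=0$ and $mA<t<(m+1)A$. Hence $Rt_*F_0$ is constant on this interval, which contains both $mA+c/2$ and $mA+c/2+\varepsilon$. So $\tau_\varepsilon:k_{\bar B}\to k_B[2]$ induces an isomorphism $H^0(\bar B)\to H^2_c(B)$. Finally, evaluation induces the isomorphism $H^2_c(B)\to H^2_c(\mathbb R^2)$. The trace is therefore $1$, a contradiction. ∎

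## 4. Truncation by phase

### 4.1. Definition

Let $\Gamma_h\subset X$ denote the graph of $h$. A *quadratic* is a polynomial of degree at most two. For $\sigma\ge0$, let $\mathcal T_\sigma$ be the class of sheaves $M$ such that
$$\operatorname{Hom}(M|_{\Gamma_h},k_{\Gamma_h})=0\quad\text{for every quadratic }h\text{ with }\Delta h>\sigma.$$
Informally, sections of $M$ are born along graphs $t=f(q)$ with $\Delta f\le\sigma$. This class is closed under quotients, extensions, sums and translations.

Let $F\in\mathcal C$ and $\mathcal H=H^0F$. Let $\mathcal S_\sigma$ be the sum of all subsheaves of $\mathcal H$ that lie in $\mathcal T_\sigma$. Then $\mathcal S_\sigma\in\mathcal T_\sigma$, and $\mathcal H/\mathcal S_\sigma$ has no nonzero subsheaf in $\mathcal T_\sigma$.

The sheaf $\mathcal S_\sigma$ is causal. Indeed, for $y\in\gamma$, propagation maps the translate of $\mathcal S_\sigma$ by $y$ into $\mathcal H$. The image lies in $\mathcal T_\sigma$, and hence in $\mathcal S_\sigma$.

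Let $F^{\le0}$ be the usual truncation, and define
$$\mathcal A_\sigma=\{G\in\mathcal C:H^{>0}G=0,\ H^0G\in\mathcal T_\sigma\},\qquad F_{(\sigma)}=\operatorname{Cone}(F^{\le0}\to\mathcal H/\mathcal S_\sigma)[-1].$$
Then $F_{(\sigma)}\in\mathcal A_\sigma$. The cone $F/F_{(\sigma)}$ of the natural map $F_{(\sigma)}\to F$ lies in degrees $\ge0$, with $H^0=\mathcal H/\mathcal S_\sigma$. Therefore
$$\operatorname{Hom}(G,F_{(\sigma)})\cong\operatorname{Hom}(G,F)\qquad\text{for all }G\in\mathcal A_\sigma .\tag{4.1}$$
That is, $F_{(\sigma)}\to F$ is the *coreflection* of $F$ in $\mathcal A_\sigma$. It is unique up to unique isomorphism. We write $\mathcal A=\mathcal A_0$.

### 4.2. Invariance

For a quadratic $h$ with Hessian eigenvalues $\lambda_1,\lambda_2$, and for $n\in\mathbb Z$, put
$$\vartheta(h,n)=\arctan\lambda_1+\arctan\lambda_2+(n-2)\pi .$$
Then $\vartheta(h,n)>0$ exactly when $n\ge3$, or $n=2$ and $\Delta h>0$. This description by the Laplacian is special to dimension two.

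**Lemma 4.1.** *If $G\in\mathcal A$, then $H^n(\Gamma_h;G)=0$ whenever $\vartheta(h,n)>0$. Conversely, if $G\in\mathcal C$ is bounded above and has this vanishing property for a dense set of quadratics $h$, then $G\in\mathcal A$.*

*Proof.* For a compactly supported sheaf $M$, we have $H^{>2}(\Gamma_h;M)=0$, and Poincaré–Verdier duality gives $H^2(\Gamma_h;M)^*=\operatorname{Hom}(M|_{\Gamma_h},k)$. This proves the first claim.

For the converse, let $M\neq0$ be causal and compactly supported. A nonzero functional on a stalk $M_x$ extends by propagation to a morphism $M\to k$ on $x-\gamma$, which is nonzero near $x$. Restricting it to steep downward paraboloids inside this cone shows that $H^2(\Gamma_h;M)\ne0$ for a nonempty open set of $h$. Applied to the top cohomology sheaf of $G$, this gives $H^{>0}G=0$.

Similarly, a nonzero morphism $H^0G|_{\Gamma_h}\to k$ extends to $\{t\le h\}$. It then restricts nontrivially to all nearby graphs that lie below $\Gamma_h$ over $\{|q|\le R\}$. If $\Delta h>0$, this contradicts the hypothesis. ∎

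**Proposition 4.2.** $\mathfrak F\mathcal A=\mathcal A$.

*Proof.* Let $h$ have nondegenerate Hessian of index $i$. Let $h^*(q)$ be the critical value of $q'\mapsto h(q')+q\cdot q'$, so that $D^2h^*=-(D^2h)^{-1}$. We claim that
$$H^n(\Gamma_h;\mathfrak FG)\cong H^{n+1-i}(\Gamma_{h^*};G),\qquad \vartheta(h,n)=\vartheta(h^*,n+1-i).\tag{4.2}$$
The second identity follows from $\arctan(-1/\lambda)=\arctan\lambda-\frac\pi2\operatorname{sgn}\lambda$.

By base change, $R\Gamma(\Gamma_h;\mathfrak FG)[-1]$ is the compactly supported cohomology of the pull-back of $G$ under $(q,q')\mapsto(q,h(q')+q\cdot q')$. After an affine change of variables this map becomes
$$(q,y)\mapsto(q,h^*(q)\pm y_1^2\pm y_2^2).$$
So it suffices to pull $G$ back by $(q,t,y)\mapsto(q,t\pm y^2)$ and integrate over $y\in\mathbb R$.

For the plus sign, the two open half-lines contribute zero by (2.1), and the result is $G$. For the minus sign, the two closed half-lines contribute zero, and Mayer–Vietoris gives $G[-1]$. This proves (4.2).

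Lemma 4.1 now gives $\mathfrak F\mathcal A\subset\mathcal A$. Equality follows since $\mathfrak F^4\cong\mathrm{id}$. ∎

For a large even integer $N$, put
$$s=2\sin(\pi/N),\qquad\delta=2s,\qquad\Psi=S_{s|q|^2/2}\circ\mathfrak F .$$
By Proposition 4.2,
$$\Psi\mathcal A=\mathcal A_\delta\supset\mathcal A.\tag{4.3}$$

**Proposition 4.3.** *For large even $N$ we have $\Psi^N\mathcal A=\mathcal A[-2]$.*

*Proof.* By (4.2), $H^n(\Gamma_h;\Psi G)\cong H^{n'}(\Gamma_{h'};G)$ with $h'=(h-s|q|^2/2)^*$. Each Hessian eigenvalue $\lambda$ is replaced by $-1/(\lambda-s)$. The phase $\vartheta$ decreases by the sum, over the two eigenvalues, of
$$a(\lambda)=\arctan\lambda-\arctan(\lambda-s).$$
The matrix of $\lambda\mapsto-1/(\lambda-s)$ has eigenvalues $e^{\pm i(\pi/2+\pi/N)}$. So the $N$th iterate of this map is the identity.

Exclude the single orbit through $\infty$, and consider an orbit $\mu_0,\dots,\mu_N=\mu_0$. We have $a(\mu_j)=\arctan\mu_j-\arctan\mu_{j+1}\pm\pi/2$. As $N$ is even, $\sum_{j<N}a(\mu_j)\in\pi\mathbb Z$. On the other hand, uniformly in the orbit,
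$$a(\mu_j)+a(\mu_{j+1})=\frac{s}{1+(\mu_j-s)^2}+\frac{s}{1+\mu_{j+1}^2}+O(s^2)=s+O(s^2).$$
Thus the sum is $\pi+O(1/N)$, and so equals $\pi$ for large $N$.

After $N$ steps the Hessian is unchanged and $\vartheta$ has dropped by $2\pi$. Hence
$$H^{n+2}(\Gamma_h;\Psi^NG)\cong H^n(\Gamma_{\tilde h};G),$$
where $h\mapsto\tilde h$ is a Hessian-preserving bijection of a dense set of quadratics. Apply Lemma 4.1. ∎

## 5. The cost of one step

In this section $F$ is generic, $\Lambda=\operatorname{ss}(F)$, and $\sigma\in\{0,\delta\}$. The cone of $F_{(0)}\to F_{(\delta)}$ is the compactly supported causal sheaf
$$Q=\mathcal S_\delta/\mathcal S_0 .$$
It lies in $\mathcal T_\delta$ and has no nonzero subsheaf in $\mathcal T_0$. Put
$$\Omega=\{q:Q_{(q,t)}\ne0\text{ for some }t\},\qquad C_\sigma=\Lambda\cap\operatorname{ss}(F_{(\sigma)}).$$
We bound the cost of $Q$ in terms of $|\Omega|$, and then bound $|\Omega|$ in terms of the area of $C_\delta\setminus C_0$.

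### 5.1. Birth and death functions

Let $M$ be causal, let $a<b$ be Lipschitz functions on a disc, and let $O=\{a(q)<t<b(q)\}$. For a morphism $\lambda:M|_O\to k_O$ and a section $v\in M(O)$, define
$$m_\lambda(q)=\inf\{t:\lambda_{(q,t)}\ne0\},\qquad n_v(q)=\inf\{t:v_{(q,t)}=0\},$$
with the value $b(q)$ if the set is empty.

The sets $\{\lambda\ne0\}$ and $\{v=0\}$ are open, and are preserved by moving inside $O$ in the directions of $\gamma$. Taking $R$ larger than the Lipschitz constants of $a$ and $b$, we see that $m_\lambda$ and $n_v$ are $R$-Lipschitz.

**Lemma 5.1.**

1. *If $M\in\mathcal T_\sigma$, then $\Delta m_\lambda\le\sigma$ on $\{a<m_\lambda<b\}$.*
2. *If $M$ has no nonzero subsheaf in $\mathcal T_\sigma$, then $\Delta n_v\ge\sigma$ on $\{a<n_v<b\}$.*

*Proof.* After a shear we may assume $\sigma=0$.

(1) Suppose $m_\lambda$ is not superharmonic. Then there are a small disc $B$ and a quadratic $h$ with $\Delta h>0$ and $a<h<b$ on $\bar B$, such that $h<m_\lambda$ on $\partial B$ and $h>m_\lambda$ somewhere in $B$. The restriction of $\lambda$ to $\Gamma_h$ over $B$ is nonzero and compactly supported. Its extension by zero contradicts $M\in\mathcal T_0$.

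(2) Suppose $n_v$ is not subharmonic. Then there are $B$ and $h$ with $\Delta h<0$ and $a<h<b$ on $\bar B$, such that $h>n_v$ on $\partial B$ and $h<n_v$ somewhere in $B$. The restriction of $v$ to $\{q\in B,\ h<t<b\}$ generates a nonzero subsheaf $k_Y\subset M$, where $Y=\{q\in B,\ h<t\le n_v\}$.

We show that $k_Y\in\mathcal T_0$, which is a contradiction. Let $\Delta h'>0$. The set $W$ where a morphism $k_Y|_{\Gamma_{h'}}\to k$ is nonzero is open in $\Gamma_{h'}\cong\mathbb R^2$ and closed in $Y\cap\Gamma_{h'}$. So $W$ is bounded, $h'>h$ in $W$, and $h'=h$ on $\partial W$. Since $h'-h$ is subharmonic, $W$ is empty. ∎

**Proposition 5.2.** *The morphism $\tau_c$ vanishes on $Q$ for every $c>\delta|\Omega|/4\pi$.*

*Proof.* Fix $\varepsilon>0$. Let $K$ be the closure of the set of $q$ over which $\tau_\varepsilon$ is nonzero on $Q$. If $|q'-q|<\varepsilon/2R$, propagation from $(q,t-\varepsilon)$ to $(q,t)$ factors through $(q',t-\varepsilon/2)$. Hence $K$ is a compact subset of the interior of $\Omega$. These sets exhaust $\Omega$ as $\varepsilon\to0$, so $\Omega$ is open.

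Apply (P3) to a smooth open set between $K$ and $\Omega$, and multiply by a cutoff. This gives a smooth function $g$ on $\mathbb R^2$ with
$$0\le g\le\delta|\Omega|/4\pi,\qquad \Delta g=-\delta\ \text{ near }K.$$
Let $M\subset Q$ be the image of the propagation morphism $S_{g+\varepsilon}Q\to Q$. It is supported over $K$. We claim that $M\in\mathcal T_0$. Then $M=0$, which proves the proposition.

Suppose there is a nonzero morphism $M|_{\Gamma_h}\to k$ with $\Delta h>0$. Put $b=h-g-\varepsilon$. Composing with propagation gives a nonzero morphism $\lambda:Q\to k$ on $\{t<b\}$, supported over $K$. The continuous function $b-m_\lambda$ then has a positive maximum at a point of $K$. Near that point, Lemma 5.1(1) gives
$$\Delta(b-m_\lambda)\ge(\Delta h+\delta)-\delta>0,$$
which is impossible. ∎

### 5.2. Sums of birth levels

The next lemma passes from individual functionals to the sum of all birth levels.

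**Lemma 5.3.** *Let $V$ be a finite-dimensional $k$-vector space. Let $m_\lambda$, for $\lambda\in V\setminus0$, be Lipschitz superharmonic functions on a disc, with $m_{\lambda+\mu}\ge\min(m_\lambda,m_\mu)$ for $\lambda\neq\mu$. Then*
$$D=\max_{\text{bases }(\lambda_i)}\ \sum_i m_{\lambda_i}$$
*is superharmonic.*

*Proof.* At each $q$, the subspaces $\{0\}\cup\{\lambda:m_\lambda(q)\ge t\}$ form a flag. Any basis adapted to this flag attains the maximum.

On a slightly smaller disc, replace each $m_\lambda$ by its inf-convolution $\inf_y\big(m_\lambda(q+y)+|y|^2/\varepsilon\big)$. This preserves the hypotheses, and the new functions converge uniformly to the old ones as $\varepsilon\to0$. So we may assume that all $m_\lambda$ are semiconcave.

Any two flags have a common adapted basis. Choose $(\lambda_i)$ adapted at both $q+y$ and $q-y$. Then
$$2D(q)\ge2\sum_im_{\lambda_i}(q)\ge D(q+y)+D(q-y)-C|y|^2 .$$
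Thus $D$ is semiconcave, and $\Delta D$ is a measure with nonpositive singular part. Since $k$ is finite, $D$ agrees at each point with one of finitely many superharmonic functions. By (P1), the absolutely continuous part of $\Delta D$ is nonpositive too. ∎

### 5.3. Local structure

Let $(q_0,t_0)$ lie on no exceptional line. Take a small box $O=B\times I$ around it, with $I=(t_-,t_+)$. In $O$ the front consists of at most two smooth graphs $t=f_\alpha(q)$, or it is a cusp edge $t=g\pm x^{3/2}$, $x\ge0$. Here $g$ and $x$ are smooth functions of $q$, and $dx\neq0$. In the cusp case put $f_\pm=g\pm x_+^{3/2}$. We take $B$ so small that these functions have values in $I$.

We use the local description of simple sheaves [STZ, §3.3]. The cone of the map from the constant complex $R\Gamma(O;F)$ to $F|_O$ is a direct sum of one shifted copy of $k_{\{t>f_\alpha\}}$ for each smooth graph. In the cusp case it is a shift of $k_{\{f_-<t\le f_+\}}$, which splits off. Hence $F|_O$ is represented by a finite complex
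$$\bigoplus_\alpha k_{\{t>f_\alpha\}}\,e_\alpha$$
whose differential has constant coefficients. Apart from the at most two generators coming from the front, all generators have $f_\alpha\equiv t_-$ and $de_\alpha=0$.

Let $Z$ be the space of degree-zero cocycles in $\bigoplus ke_\alpha$. The sheaves of coboundaries $\mathcal B$ and cocycles $\mathcal Z$ are subsheaves of the constant sheaf $Z_O$. We can write
$$\mathcal H=\mathcal Z/\mathcal B,\qquad\mathcal S_\sigma=\mathcal Z_\sigma/\mathcal B,\qquad \mathcal B\subset\mathcal Z_\sigma\subset\mathcal Z .$$
For nonzero $v\in Z$ and $\lambda\in Z^*$, put
$$a_v=\max\{f_\alpha:e_\alpha\text{ occurs in }v\},\qquad b_\lambda=\min\big(\{f_\alpha:\lambda(de_\alpha)\ne0\}\cup\{t_+\}\big).$$
Then $v$ is a section of $\mathcal H/\mathcal S_\sigma$ on $\{t>a_v\}$, and $\lambda$ is a morphism $\mathcal S_\sigma\to k$ on $\{t<b_\lambda\}$. The corresponding function $n_v\ge a_v$ is the level at which $v$ enters $\mathcal Z_\sigma$. The function $m_\lambda\le b_\lambda$ is the level at which $\lambda$ becomes nonzero on $\mathcal Z_\sigma$.

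Shrink $I$, and then $B$, so that for both values of $\sigma$ each of these finitely many functions is either a constant $t_\pm$, or takes its values in $I$ and equals $t_0$ at $q_0$. For functions of the second kind, Lemma 5.1 gives
$$\Delta m_\lambda\le\sigma\ \text{ on }\{m_\lambda<b_\lambda\},\qquad\Delta n_v\ge\sigma\ \text{ on }\{n_v>a_v\}.\tag{5.1}$$

For fixed $q$, the stalks $\mathcal Z_\sigma(q,t)$ form an increasing flag in $Z$. We count its jumps with multiplicity, and define
$$D_\sigma(q)=t_+\dim Z-\int_I\dim\mathcal Z_\sigma(q,t)\,dt .$$
If $(v_i)$ is a basis adapted to the flag at $q$, with dual basis $(\lambda_i)$, then $n_{v_i}(q)=m_{\lambda_i}(q)$, and these numbers sum to $D_\sigma(q)$. Consequently
$$D_\sigma=\max_{\text{bases of }Z^*}\sum_i m_{\lambda_i}=\min_{\text{bases of }Z}\sum_i n_{v_i}.\tag{5.2}$$

**Lemma 5.4.** *We have $\Delta D_\sigma\in L^1_{\rm loc}(B)$. If the front in $O$ is empty or a single smooth sheet $t=f(q)$, then*
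$$\Delta D_\sigma=j_\sigma\,\Delta f+\sigma\,l_\sigma\quad\text{a.e.}$$
*Here $j_\sigma(q)$ is the multiplicity of the jump at the sheet, and $l_\sigma(q)$ is the number of other jumps in $I$. The first term is absent if there is no sheet.*

*Proof.* Let $\eta=C|q|^2$, with $x_+^{3/2}$ added in the cusp case. For large $C$, the function $\Delta\eta$ is integrable and dominates $\delta$ and all $|\Delta f_\alpha|$.

Then $b_\lambda-\eta$ is superharmonic. The function $m_\lambda-\eta$ lies below it, and by (5.1) is superharmonic where the two differ. So $m_\lambda-\eta$ satisfies the local super-mean-value inequality everywhere. In the same way, $-n_v-\eta$ is superharmonic. Apply Lemma 5.3 to these two families. By (5.2),
$$-(\dim Z)\Delta\eta\le\Delta D_\sigma\le(\dim Z)\Delta\eta ,$$
which proves the first claim.

For the second, fix a basis and work on the set of $q$ where it is adapted. By (P1), almost everywhere on this set $\Delta D_\sigma$ is the sum of the absolutely continuous parts of the $\Delta m_{\lambda_i}$, and these agree with those of the $\Delta n_{v_i}$. A level equal to $t_\pm$ contributes $0$. A level equal to $f(q)$ contributes $\Delta f$, again by (P1). At any other level both inequalities in (5.1) apply, and the contribution is $\sigma$. ∎

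**Lemma 5.5.** *For almost every point of $\Lambda$, the jump at its front point has multiplicity at most one, and exactly one of $F_{(\sigma)}$ and $F/F_{(\sigma)}$ is locally constant near that front point.*

*Proof.* It suffices to consider a box containing a single smooth sheet $t=f(q)$.

We may assume that $\Delta f\ne\sigma$ throughout the box. Indeed, $(\Delta f-\sigma)\,dq_1\wedge dq_2$ is the restriction of a constant two-form, which a linear shear turns into $\operatorname{Im}(dz_1\wedge dz_2)$. If it vanished on a set of positive measure, it would vanish on all of $L(F)$ by analyticity. The sheared torus would then be a closed minimal surface in $\mathbb C^2$, which is impossible.

Consider the set of $q$ at which $n_v(q)=m_\lambda(q)=f(q)$ for some $v$ with $a_v=t_-$ and some $\lambda$ with $b_\lambda=t_+$. By (5.1) and (P1), $\Delta f=\sigma$ a.e. on this set. So it is null, and we discard it.

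If the flag at $q$ jumps from $Z_-$ to $Z_+\neq Z_-$ at level $f(q)$, then $n_v(q)=f(q)$ for all $v\in Z_+\setminus Z_-$. Likewise $m_\lambda(q)=f(q)$ for all $\lambda$ that vanish on $Z_-$ but not on $Z_+$. If there is no jump, $\mathcal Z_\sigma$ is constant near $(q,f(q))$. There are three cases.

*(a) $\mathcal H$ is constant in the box.* Then all $a_v=t_-$ and all $b_\lambda=t_+$. So there is no jump at level $f(q)$, and both $\mathcal S_\sigma$ and $\mathcal H/\mathcal S_\sigma$ are locally constant there.

*(b) A class of $\mathcal H$ is born along the sheet.* Then $\mathcal B=0$, all $b_\lambda=t_+$, and $a_v=t_-$ exactly on a hyperplane $Z'\subset Z$. Where there is no jump, $\mathcal S_\sigma$ is locally constant.

Where there is a jump, we must have $Z_-=Z_+\cap Z'$, so the multiplicity is one. For nearby $q$ there is then a single nearby jump level $\nu(q)$, equal to both $n_v$ and $m_\lambda$ for fixed $v\notin Z'$ and $\lambda$. By (5.1),
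$$\nu\ge f,\qquad\Delta\nu\le\sigma,\qquad\Delta\nu=\sigma\ \text{ on }\{\nu>f\}.$$
Since $\nu-f$ attains the value zero, the minimum principle forces $\sigma-\Delta f>0$. By (P2) we may discard the free boundary. At the remaining points with a jump at the sheet, $\nu\equiv f$ locally. There $\mathcal H/\mathcal S_\sigma$ is locally constant, with stalk $Z'/Z_-$.

*(c) A class $z$ of $\mathcal H$ dies along the sheet.* Then $\mathcal Z=Z_O$, all $a_v=t_-$, and $b_\lambda=t_+$ exactly when $\lambda(z)=0$. Where there is no jump, $\mathcal H/\mathcal S_\sigma$ is locally constant.

Where there is a jump, we must have $Z_+=Z_-\oplus kz$. The jump level now satisfies $\nu\le f$ and $\Delta\nu\ge\sigma$, with $\Delta\nu=\sigma$ on $\{\nu<f\}$. Applying (P2) to $f-\nu$, we may again assume $\nu\equiv f$ locally. There $\mathcal S_\sigma$ is locally constant, with stalk $Z_-$.

Exactly one cohomology sheaf of $F$ is nonconstant across the sheet. So near almost every point of the sheet, exactly one of the sheaves $\mathcal S_\sigma$, $\mathcal H/\mathcal S_\sigma$ and $H^nF$ $(n\ne0)$ is nonconstant. These are the cohomology sheaves of $F_{(\sigma)}$ and $F/F_{(\sigma)}$. ∎

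### 5.4. The area swept out

**Proposition 5.6.** *Up to a null set, $C_0\subset C_\delta$. Moreover*
$$\delta|\Omega|\le(1+\delta)\operatorname{Area}(C_\delta\setminus C_0).$$

*Proof.* Discard the null sets of Lemma 5.5. Then $F/F_{(\sigma)}$ is locally constant near the front points of $C_\sigma$, and $F_{(\sigma)}$ is locally constant near those of $\Lambda\setminus C_\sigma$.

At a point of $C_0\setminus C_\delta$, the sheaves $\mathcal H/\mathcal S_0$, $\mathcal S_\delta$ and $H^nF$ $(n\ne0)$ would all be locally constant. So would $\mathcal S_0=\ker(\mathcal S_\delta\to\mathcal H/\mathcal S_0)$, and hence $F$. This is false, which proves the first claim.

Put $E=C_\delta\setminus C_0$, a bounded set. Near the front points of $\Lambda\setminus E$, either both $F_{(\sigma)}$ or both $F/F_{(\sigma)}$ are locally constant. So $Q$ is locally constant there, and $j_0=j_\delta$. On $E$ we have $|j_0-j_\delta|\le1$.

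Consider the bounded, compactly supported function
$$U(q)=\int_{\mathbb R}\dim Q_{(q,t)}\,dt .$$
Over a non-exceptional point $q_0$ there are finitely many jump levels. Choose disjoint boxes around them. Near $q_0$, the function $U$ is a constant plus the sum of $D_0-D_\delta$ over these boxes. By Lemma 5.4, $\Delta U$ is therefore locally integrable off the finite exceptional set, and almost everywhere
$$\Delta U(q)\le-\delta\,l(q)+\sum_{x\in E_q}|\Delta f_x(q)| .$$
Here $E_q$ is the fibre of $E$ over $q$, the function $f_x$ defines the sheet through $x$, and $l(q)$ counts the jumps of $\mathcal S_\delta$ off the front.

If $q\in\Omega$, then $\dim Q_{(q,t)}$ jumps upward somewhere. So $l(q)\ge1$ or $E_q\ne\emptyset$.

The area element of the graph of $\nabla f_x$ is
$$J_x=\sqrt{(1-\det D^2f_x)^2+(\Delta f_x)^2}=\sqrt{\det\big(1+(D^2f_x)^2\big)}\ \ge\ \max(1,|\Delta f_x|).$$
Therefore, off the exceptional set,
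$$\Delta U\le W:=-\delta\,1_\Omega+(1+\delta)\sum_{x\in E_q}J_x .$$
The function $W$ is integrable, compactly supported and bounded below. Thus $U-\frac1{2\pi}\log|\cdot|*W$ is superharmonic off a finite set and locally bounded below. It extends superharmonically across that set, so $\Delta U\le W$ on all of $\mathbb R^2$. Integrating gives
$$0\le-\delta|\Omega|+(1+\delta)\operatorname{Area}(E).\qquad∎$$

## 6. Proof of the theorem

### 6.1. The inequality

Fix a large even $N$, with $s,\delta,\Psi$ as in §4. Let $F$ be admissible, with $\Psi^{-j}F$ generic for $0\le j<N$. We prove that
$$4\pi A\le(1+C/N)\operatorname{Area}(L(F))\tag{6.1}$$
for an absolute constant $C$. By Lemma 2.2 the same bound then holds for $L$, and letting $N\to\infty$ proves the inequality.

**The filtration.** By (4.3) and Proposition 4.3,
$$\mathcal A\subset\Psi\mathcal A\subset\dots\subset\Psi^N\mathcal A=\mathcal A[-2].$$
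Let $G_j\to F$ be the coreflection of $F$ in $\Psi^j\mathcal A$. The universal property gives morphisms $G_0\to\dots\to G_N$ over $F$. Together with (2.2), it also gives an isomorphism $G_N\cong G_0^+$ over $F$, in the notation of Proposition 3.1.

The functor $\Psi^{-j}$ turns $G_j\to G_{j+1}$ into
$$(\Psi^{-j}F)_{(0)}\to(\Psi^{-j}F)_{(\delta)},$$
so §5 applies to every step.

**The total area.** Put $\Lambda=\operatorname{ss}(F)$ and $E_j=\Lambda\cap\operatorname{ss}(G_j)$. By Proposition 5.6, these sets increase with $j$ up to null sets.

By (2.2), $H^{n-2}F\cong T_AH^nF$. Hence $G_0=0$ for $t\ll0$, and $G_0\to F$ is an isomorphism for $t\gg0$. So $E_0$ contains one end of $\Lambda$ and misses the other. Also, $E_N$ is the translate of $E_0$ by $-A$. It follows that $E_N\setminus E_0$ meets almost every fibre of $\Lambda\to L(F)$ exactly once. Therefore
$$\sum_{j<N}\operatorname{Area}(E_{j+1}\setminus E_j)=\operatorname{Area}(L(F)).\tag{6.2}$$

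**The total cost.** The functor $\Psi$ acts on $\mathbb C^2$ by $(q,p)\mapsto(p,-q+sp)$. This map preserves the quadratic form $|q|^2-s\,q\cdot p+|p|^2$. So all its powers distort area by a factor at most $1+O(1/N)$.

Fix $\varepsilon>0$. By Propositions 5.2 and 5.6, the morphism $\tau_{c_j}$ vanishes on the cone of $G_j\to G_{j+1}$, where
$$c_j=\frac{1+C/N}{4\pi}\operatorname{Area}(E_{j+1}\setminus E_j)+\frac\varepsilon N .$$
By naturality of $\tau$, the morphism $\tau_{c_j}:T_{c_j}G_{j+1}\to G_{j+1}$ then factors through $G_j$.

**A constructible cut.** The complex $G_0$ need not be constructible, so we add one more step. Let $\mathcal S_0=H^0G_0\subset\mathcal H=H^0F$. By compactness there is a finite set $P\subset X$ with the following property: for each $y\in\operatorname{supp}\mathcal H$, some $x\in P$ satisfies
$$x\in y-\varepsilon\partial_t+\gamma,\qquad y\in x+\operatorname{int}\gamma .$$
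Let $\mathcal S^\flat\subset\mathcal S_0$ be the image of the propagation morphism
$$\bigoplus_{x\in P}(\mathcal S_0)_x\otimes k_{x+\operatorname{int}\gamma}\longrightarrow\mathcal H .$$
It is causal and constructible, being the image of a morphism of such sheaves. By the choice of $P$, the morphism $\tau_\varepsilon$ vanishes on $\mathcal S_0/\mathcal S^\flat$.

Put $G=\operatorname{Cone}(F^{\le0}\to\mathcal H/\mathcal S^\flat)[-1]$. This complex is constructible, and there is a morphism $G\to G_0$ over $F$ with cone $\mathcal S_0/\mathcal S^\flat$. So $\tau_\varepsilon:T_\varepsilon G_0\to G_0$ factors through $G$.

**Conclusion.** Let $c=\varepsilon+\sum_jc_j$. Composing the factorizations gives
$$T_cG^+\to T_cG_0^+\cong T_cG_N\to\dots\to T_\varepsilon G_0\to G .$$
The composite of this morphism with $\iota:G\to F$ is $\tau_c\circ T_c\iota^+$. Proposition 3.1 and (6.2) now give
$$A\le c=\frac{1+C/N}{4\pi}\operatorname{Area}(L(F))+2\varepsilon .$$
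This proves (6.1).

### 6.2. The equality case

Suppose $\operatorname{Area}(L)=4\pi^2r^2$. Then $L$ minimizes area in its Hamiltonian class, so its Lagrangian angle $\theta$ is harmonic [Oh2].

Let $z$ be the position vector. On $\mathbb T_r$ we have $\langle iz,dz\rangle=r^2d\theta$, and $[d\theta/2\pi]$ is a primitive integral class. Hamiltonian isotopies preserve both cohomology classes. Using harmonicity and $H=i\nabla\theta$, we obtain Minicozzi's identity [Mi]:
$$2\operatorname{Area}(L)=-\int_L\langle H,z\rangle=\int_L\langle\nabla\theta,iz\rangle=r^2\int_L|\nabla\theta|^2 .$$
So $\int_L|\nabla\theta|^2=8\pi^2$. We could now quote the equality case in [LY], but there is a short direct argument.

A nonzero harmonic one-form on a torus has no zeros. So the infinite cyclic cover of $L$ has conformal coordinates $(\theta,y)\in\mathbb R\times\mathbb R/\ell\mathbb Z$. Since $2\pi\ell=\int_L|\nabla\theta|^2$, we have $\ell=4\pi$.

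Let $K(z_1,z_2)=(-\bar z_2,\bar z_1)$, so that $K^2=-1$ and $Ki=-iK$. With the appropriate sign of $y$, the definition of the Lagrangian angle gives $z_\theta=e^{i\theta}Kz_y$. The bounded function $Y=e^{-i\theta/2}z$ then satisfies
$$Y_\theta=KY_y-\tfrac i2Y,\qquad\text{and hence}\qquad Y_{\theta\theta}+Y_{yy}=-\tfrac14Y .$$

Expand $Y$ in a Fourier series in $y$, with frequencies $m/2$. Boundedness forces the modes with $m\ge2$ to vanish and the mode $m=1$ to be independent of $\theta$. By the first-order equation, the mode $m=0$ contributes a constant $z_0$ to $z$, and
$$z=z_0+e^{i\theta/2}\big(a\cos\tfrac y2+iKa\,\sin\tfrac y2\big)$$
for some $a\in\mathbb C^2$.

The vectors $a$ and $iKa$ are Hermitian-orthogonal and have equal length. The value of the area gives $|a|=\rho$. So $L-z_0$ is a unitary image of $L_0$, and hence of $\mathbb T_r$. The converse is clear. ∎
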